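\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{ppsn}[dfn]{Proposition}
\newtheorem{xmpl}[dfn]{Example}
\newtheorem{rmrk}[dfn]{Remark}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IU}{\mathbb{U}}
\newcommand{\clb}{\mathcal{B}}
\newcommand{\clc}{\mathcal{C}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clk}{\mathcal{K}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\clm}{\mathcal{M}}
\newcommand{\cln}{\mathcal{N}}
\newcommand{\clp}{\mathcal{P}}
\newcommand{\clq}{\mathcal{Q}}
\newcommand{\cls}{\mathcal{S}}
\newcommand{\clt}{\mathcal{T}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Mor}{{\rm Mor}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\lgl}{\langle}
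\newcommand{\rgl}{\rangle}
\newcommand{\pf}{\noindent{\it Proof :}\\}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf Quantum Isometry Groups: the Noncompact Case}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend the quantum isometry groups of \cite{gos}, \cite{BG} to noncompact
spaces. Every connected noncommutative manifold with a tracial volume and a
regular, locally summable Laplacian has a universal quantum group of
isometries, and so does every proper metric space. These are locally compact
quantum groups in the sense of Kustermans and Vaes; in particular, we construct
their Haar weights. Both results come from a Tannaka--Krein theorem which
produces exactly the second countable locally compact quantum groups with
trivial scaling group.
\end{abstract}

\section{Introduction}

Goswami \cite{gos} attached to a compact noncommutative manifold the universal
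compact quantum group whose action commutes with the Laplacian. Bhowmick and
Goswami \cite{BG} computed it for spheres and tori and showed that it is
compatible with Rieffel deformation. Their closing question, whether a compact
connected classical manifold can have genuinely quantum isometries, was answered
in the negative in \cite{GJ}. A parallel theory exists for finite metric spaces
\cite{ban} and for several classes of compact ones \cite{gos2}, \cite{CG}.
Compactness enters these constructions twice. The universal algebra is assembled
from finite dimensional representations, and Woronowicz's theory then supplies
its Haar state.

Classically, compactness is not needed. By a theorem going back to van Dantzig
and van der Waerden \cite{DW}, the isometry group of a connected Riemannian
manifold, or of a proper metric space, is locally compact. One therefore expects
spaces like the Moyal plane to have a quantum isometry group which is locally
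compact in the sense of Kustermans and Vaes \cite{KV}. The difficulty is that
Haar weights are among the axioms of \cite{KV}, so they have to be built for a
quantum group known only through a universal property. The closest earlier work
is that of Rollier and Vaes \cite{RV}, who did this for connected locally finite
graphs, and its extension by Rollier \cite{rol} to discrete quantum structures.
Their methods use the discreteness of the space and produce multiplier Hopf
algebras. We know of no earlier general existence theorem for spaces which are
neither compact nor discrete.

Our aim is to give such a theorem. We prove that a locally compact quantum
isometry group exists for
\begin{itemize}
\item every connected noncommutative manifold with a semifinite tracial volume
whose Laplacian is regular and locally summable (Theorem \ref{manifold}). No
completeness or bounded geometry is assumed, and in the compact case one recovers
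the quantum group of \cite{gos};
\item every proper metric space, with no further hypothesis (Theorem
\ref{metric}). For graphs one recovers the quantum group of \cite{RV}.
\end{itemize}

Both are deduced from Theorem \ref{TK}, a locally compact counterpart of
Woronowicz's Tannaka--Krein theorem \cite{woro}. It says that any family of
operators between tensor powers of a real Hilbert space has a locally compact
quantum symmetry group, provided that a partial trace is semifinite on the
intertwiners which the family generates. As in \cite{woro} and \cite{RV}, we
start from the intertwiners. We then construct the \emph{dual} quantum group
first, as their commutant, and obtain its Haar weight from Connes' spatial
theory. For metric spaces we also need a measure preserved by all quantum
isometries at once. We get it by adapting the covering argument of Haar and
Weil (compare \cite{loomis}).

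Inner products are linear in the second variable, and
$\omega_{\xi,\eta}=\lgl\xi,\cdot\,\eta\rgl$. The symbol $\ot$ denotes the
minimal tensor product for $C^*$-algebras and the spatial one for von Neumann
algebras. We write $M(\cdot)$ for multiplier algebras and `n.s.f.' for normal
semifinite faithful.

\section{A locally compact Tannaka--Krein theorem}

\subsection{Some known results}

A locally compact quantum group \cite{KV} is a von Neumann algebra $\clm$ with a
normal unital coassociative $*$-homomorphism
$\hat\Delta:\clm\to\clm\ot\clm$ which admits a left and a right invariant
n.s.f. weight. Right invariance of $\psi$ means that
$\psi((\id\ot\omega)\hat\Delta(x))=\omega(1)\psi(x)$ whenever
$\omega\in\clm_*^+$, $x\geq0$ and $\psi(x)<\infty$. It is second countable if
$\clm_*$ is separable. Besides standard modular theory, we use the following.

\medskip\noindent
{\bf (F1)} (\cite{kus}, \cite{MRW}) Let $G$ be the dual of
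$(\clm,\hat\Delta)$ and $\clq=C_0^u(G)$ its universal $C^*$-algebra. There is a
unitary $\IU$ whose slices $(\omega\ot\id)(\IU)$, $\omega\in\clm_*$, are dense in
$\clq$ and whose slices on the other leg generate $\clm$. The map
$\pi\mapsto(\id\ot\pi)(\IU)$ is a bijection from the nondegenerate
representations of $\clq$ on a Hilbert space $\cle$ onto the unitaries
$V\in\clm\ot\clb(\cle)$ with $(\hat\Delta\ot\id)(V)=V_{13}V_{23}$. We choose the
coproduct of $G$ so that $(\id\ot\Delta)(\IU)=\IU_{12}\IU_{13}$. A homomorphism
$H\to G$ is a nondegenerate $*$-homomorphism $\clq\to M(C_0(H))$ intertwining
the coproducts.

\medskip\noindent
{\bf (F2)} (\cite{haa}) Let $T$ be an n.s.f. operator valued weight onto a von
Neumann subalgebra, and $\theta,\theta'$ n.s.f. weights on this subalgebra. Then
$\theta\circ T$ is n.s.f., $\sigma^{\theta\circ T}$ extends $\sigma^\theta$, and
$[D(\theta'\circ T):D(\theta\circ T)]_t=[D\theta':D\theta]_t$.

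\medskip\noindent
{\bf (F3)} (\cite{con}) Let $\theta$ be an n.s.f. weight on a von Neumann algebra
$\clc\subseteq\clb(\clf)$, with GNS map $\Lambda$. A vector $\xi\in\clf$ is
$\theta$-bounded if $R(\xi):\Lambda(c)\mapsto c\xi$ is bounded, and then
$\Theta(\xi):=R(\xi)R(\xi)^*\in\clc'$. There are $\theta$-bounded vectors
$\xi_i$ with $\sum_i\Theta(\xi_i)=1$. If $A$ is positive, self-adjoint and
injective, and $A^{it}cA^{-it}=\sigma^\theta_{-t}(c)$ for $c\in\clc$, then there
is an n.s.f. weight $\psi$ on $\clc'$ such that
$$\psi(\Theta(\xi))=\|A^{1/2}\xi\|^2\in[0,\infty]$$
for every $\theta$-bounded $\xi$.

\subsection{Tensor systems}

Fix a separable Hilbert space $\clh\neq0$, an antiunitary involution $j$ on it,
and an orthonormal basis $(e_i)$ with $je_i=e_i$. Put
$$\clh_n=\clh^{\ot n},\qquad \clf=\bigoplus_{n\geq1}\clh_n,\qquad
j(\xi_1\ot\cdots\ot\xi_n)=j\xi_n\ot\cdots\ot j\xi_1 .$$
There is no summand $n=0$, because the regular representation of a noncompact
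group does not contain the trivial one. Let $p_n$ be the projection onto
$\clh_n$ and $q=1-p_1$. We identify both $\clf\ot\clh$ and $\clh\ot\clf$ with
$q\clf$, and extend operators between subspaces of $\clf$ by zero. For
$\zeta\in\clh_k$ define $s_\zeta\xi=\xi\ot\zeta$, and write $s_i=s_{e_i}$.

The right and left partial traces of a positive operator $y$ on $q\clf$ are
$$T_r(y)=(\id\ot\Tr)(y)=\sum_is_i^*ys_i,\qquad
T_l(y)=(\Tr\ot\id)(y)=jT_r(jyj)j .$$
They lie in the extended positive cone of $\clb(\clf)$. Call $c\in\clb(\clf)$
\emph{bendable} if $c=cq$ and $T_r(c^*c)$ is bounded. In that case
$\tilde c\,\xi=\sum_ic(\xi\ot e_i)\ot e_i$ defines a bounded operator, and
\begin{equation}\label{bend}
s_i^*\tilde c=cs_i,\qquad \tilde c^{\,*}\tilde c=T_r(c^*c).
\end{equation}
The operator $\tilde c^{\,*}$ is again bendable, and bending it gives $c^*$.

\begin{dfn}\rm
A \emph{tensor system} is a von Neumann algebra $\clc\subseteq\clb(\clf)$ such
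that
\begin{enumerate}
\item[(T1)] $p_n\in\clc$ for all $n$, and $c\ot1_\clh\in\clc$ for all $c\in\clc$;
\item[(T2)] $j\clc j=\clc$;
\item[(T3)] $T_r$ maps $(q\clc q)_+$ into the extended positive cone of $\clc$;
\item[(T4)] $\tilde c\in\clc$ for every bendable $c\in\clc$.
\end{enumerate}
It is \emph{proper} if no nonzero vector of $\clh_2$ is annihilated by all
bendable elements of $\clc p_2$.
\end{dfn}

By (T2), the left handed versions of (T1) and (T3) also hold. Intersections of
tensor systems are tensor systems, so each subset of $\clb(\clf)$ generates one.

Let $u$ be a unitary on $\clh\ot\cle$, where $\cle$ is any Hilbert space. Write
$u_{\xi,\eta}=(\omega_{\xi,\eta}\ot\id)(u)$ and $u_{kl}=u_{e_k,e_l}$. We say that
$u$ is \emph{orthogonal} if every $u_{kl}$ is self-adjoint. Put
$u^{(n)}=u_{1,n+1}\cdots u_{n,n+1}$ (leg notation) on $\clh_n\ot\cle$, and
$$\bu=\bigoplus_nu^{(n)},\qquad
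\Mor(u)=\{c\in\clb(\clf):(c\ot1)\bu=\bu(c\ot1)\}.$$

We shall twice use the following observation. Let $u$ be orthogonal, and let
$z_l,z_k'$ be vectors in $\cle_0\ot\cle$ for some Hilbert space $\cle_0$. Write
$z^\chi=(\lgl\chi|\ot1)z$. Suppose that, for each $\chi$ in some orthonormal
basis of $\cle_0$, the sequence $(z_l^\chi)_l$ is square summable and
$z_k'^{\chi}=\sum_lu_{kl}z_l^\chi$. Using the unitarity of $u$ for each $\chi$
and then summing over $\chi$, we get
\begin{equation}\label{sq}
\sum_k\|z_k'\|^2=\sum_l\|z_l\|^2\quad\mbox{in }[0,\infty].
\end{equation}
The same holds with $u_{lk}$ in place of $u_{kl}$, as these are the entries of
$u^*$.

\begin{lmma}\label{mor}
(i) If $u$ is orthogonal, then $\Mor(u)$ is a tensor system.\\
(ii) If $u$ is unitary and $\Mor(u)$ contains a proper tensor system $\clc$,
then $u$ is orthogonal.
\end{lmma}
\pf
On $\clf\ot\clh\ot\cle$ the operator $\bu$ acts as $\bu_{13}u_{23}$. Let $c$ be
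bendable. Then $c\in\Mor(u)$ means $\bu(c\ot1)u_{23}^*=(c\ot1)\bu_{13}$, and
$\tilde c\in\Mor(u)$ means $\bu_{13}u_{23}(\tilde c\ot1)=(\tilde c\ot1)\bu$.
Multiply the first equation by $s_k$ on the right and the second by $s_k^*$ on
the left. By (\ref{bend}), they become
\begin{align}
\bu\sum_lcs_l\ot u_{kl}^*&=(cs_k\ot1)\bu\quad\mbox{for all }k,\label{m1}\\
\bu\sum_lcs_l\ot u_{kl}&=(cs_k\ot1)\bu\quad\mbox{for all }k,\label{m2}
\end{align}
respectively, with strongly convergent sums.

(i) Condition (T1) is clear. Condition (T2) follows from
$(u^{(n)}_{\xi,\eta})^*=u^{(n)}_{j\xi,j\eta}$, and (T4) holds because (\ref{m1})
and (\ref{m2}) coincide. For (T3), let $y\in q\Mor(u)q$ be positive, so that
$\bu_{13}^*y_{12}\bu_{13}=u_{23}y_{12}u_{23}^*$. The quadratic form of
$T_r(y)\ot1$ is $F(\zeta)=\sum_l\|(y^{1/2}s_l\ot1)\zeta\|^2$. We have
$$F(\bu\zeta)=\sum_k\Big\|\sum_l(y^{1/2}s_l\ot u_{kl})\zeta\Big\|^2=F(\zeta)$$
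by (\ref{sq}), which applies since $\sum_l\|s_l^*y^{1/2}\chi\|^2<\infty$ for
every $\chi\in\clf$. Hence the spectral projections of $T_r(y)$ lie in $\Mor(u)$.

(ii) Both (\ref{m1}) and (\ref{m2}) hold for every bendable $c\in\clc p_2$. So,
for $\xi\in\clh$ and $\omega\in\clb(\cle)_*$, every such $c$ annihilates
$\xi\ot\sum_l\omega(u_{kl}-u_{kl}^*)e_l$. Properness gives $u_{kl}=u_{kl}^*$.
\qed

\subsection{Construction of the Haar weights}

Fix a proper tensor system $\clc$ and put $\clm=\clc'$. Every $x\in\clm$ is block
diagonal, $x=\bigoplus_nx_n$. Define
$$\hat\Delta(x)=\bigoplus_{n,k}x_{n+k}\quad\mbox{on}\quad
\clf\ot\clf=\bigoplus_{n,k}\clh_n\ot\clh_k .$$
By (T1) and (T2), $\hat\Delta(x)$ commutes with $\clc\ot1$ and $1\ot\clc$. Thus
$\hat\Delta:\clm\to\clm\ot\clm$ is a normal unital $*$-homomorphism, and it is
plainly coassociative.

For an operator $v$ on $\clh$, let $v^{[1]}$ denote $v$ acting on the first leg
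of each $\clh_n$, and $v^{[2]}$ the same on the second leg, for $n\geq2$. Fix a
positive injective trace class operator $\rho$ on $\clh$. Let $\theta$ be the
restriction to $\clc$ of the weight $\Tr(\rho^{[1]}\,\cdot\,)$.

\begin{lmma}\label{semi}
$T_r$ and $T_l$ are n.s.f. operator valued weights from $q\clc q$ to $\clc\ot1$
and $1\ot\clc$ respectively, and $\theta$ is an n.s.f. weight.
\end{lmma}
\pf
Only semifiniteness needs proof. The bendable elements of $q\clc q$ form a left
ideal. It contains $1_{\clh}^{\ot n}\ot|c|$ for all $n\geq0$ and all bendable
$c\in\clc p_2$. These operators have no common kernel in $q\clf$, so the ideal is
weakly dense. Thus $T_r$ is semifinite, and so is $T_l$, by (T2).

The weight $\theta$ is the sum of its restrictions $\theta_n$ to the corners
$p_n\clc p_n$. Since $\theta_1$ is finite and $\theta_{n+1}=\theta_n\circ T_r$,
all of them are semifinite. \qed

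\begin{lmma}\label{erg}
If $v\in\clb(\clh)$ and $v^{[1]}$ commutes with $\clc$, then $v$ is a scalar.
\end{lmma}
\pf
By (T2), the operator $x=jvj$, acting on the last leg, commutes with $\clc$. For
bendable $c\in\clc p_2$ this gives $(1\ot x)\tilde c=\tilde c\,x$. By
(\ref{bend}), this says $c(1\ot x^{T})=c(x\ot1)$, where $x^T$ is the transpose.
Properness yields $1\ot x^T=x\ot1$, so $x$ is a scalar. \qed

The next lemma is the main point. It shows that the modular group of $\theta$ is
implemented on a single leg.

\begin{lmma}\label{mod}
There is a positive self-adjoint injective operator $B$ on $\clh$ such that
$A=B^{[1]}$ satisfies $A^{it}cA^{-it}=\sigma^\theta_{-t}(c)$ for all $c\in\clc$.
\end{lmma}
\pf
On $q\clc q\subseteq\clb(\clh\ot\clf)$ we compare the restriction of $\theta$
with the n.s.f. weight
$$\theta'=\theta\circ T_l=\Tr(\rho^{[2]}\,\cdot\,).$$
The first is invariant under conjugation by the unitaries of $1\ot\clc$, so its
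modular group fixes $1\ot\clc$ pointwise. For the second, (F2) gives
$\sigma_t^{\theta'}(1\ot c)=1\ot\sigma^\theta_t(c)$. Hence
$w_t=[D\theta':D(\theta|_{q\clc q})]_t$ satisfies
\begin{equation}\label{w}
w_t(1\ot c)=(1\ot\sigma^\theta_t(c))w_t,\qquad c\in\clc .
\end{equation}
The $p_n$, $n\geq2$, lie in the centralizers of both weights. So $w_t$ is block
diagonal, with blocks $w_{t,n}=[D\theta_n':D\theta_n]_t$. For $n\geq2$ we have
$\theta'_{n+1}=\theta'_n\circ T_r$ and $\theta_{n+1}=\theta_n\circ T_r$, whence
$w_{t,n+1}=w_{t,n}\ot1$ by (F2). Thus $w_t$ acts only on the first two legs.

Slicing (\ref{w}), we see that each $v=(\omega\ot\id)(w_{t,2})$ satisfies
$v^{[1]}c=\sigma_t^\theta(c)v^{[1]}$. By Lemma \ref{erg}, $v^*v$ and $vv^*$ are
scalars. Normalizing a nonzero slice, we obtain a unitary $v_t$ such that
$v_t^{[1]}$ implements $\sigma_t^\theta$. It is unique up to a phase, again by
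Lemma \ref{erg}. Keeping $\omega$ fixed, it can be chosen strongly continuous
near any given $t$. So $t\mapsto v_t$ is a continuous projective representation
of $\IR$. By \cite{barg} it lifts to a strongly continuous unitary group, which
we write as $B^{-it}$. \qed

\begin{lmma}\label{frob}
If $\xi\in\clf$ is $\theta$-bounded and $\zeta\in\clh_k$, then $\xi\ot j\zeta$ is
$\theta$-bounded and $\Theta(\xi\ot j\zeta)=s_\zeta^*\,\Theta(\xi)s_\zeta$.
\end{lmma}
\pf
Let $\pi_\theta$ be the GNS representation. For bendable $c\in\clc$ we have
$\theta(\tilde c^{\,*}\tilde c)=\theta(T_r(c^*c))=\theta(c^*c)$. So
$Y\Lambda(c)=\Lambda(\tilde c)$ defines an isometry. We determine the closures of
its domain and range.

Suppose that $c=cq$ and $\theta(c^*c)<\infty$. Then $h=T_r(c^*c)$ has
$\theta(h)<\infty$, so it is a densely defined operator affiliated with $\clc$.
Let $z_n=1_{[0,n]}(h)$. The operators $c_n=c(z_n\ot1)$ are bendable and tend
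strongly to $c$, and
\begin{equation}\label{appr}
\|\Lambda(c)-\Lambda(c_n)\|^2=\theta(h)-\theta(hz_n)\longrightarrow0 .
\end{equation}
We extend $Y$ by continuity to all such $\Lambda(c)$. We extend it by zero to
their orthogonal complement, which is spanned by the $\Lambda(c)$ with $c=cp_1$.

Suppose next that $b=qb$ and $\theta(b^*b)<\infty$. By Lemma \ref{semi} there are
positive bendable $y_\lambda\in q\clc q$ increasing to $q$. Then $b^*y_\lambda$
is bendable. By (T4) and the sentence after (\ref{bend}), $y_\lambda b=\tilde c$
for some bendable $c\in\clc$. Since $\Lambda(y_\lambda b)\to\Lambda(b)$, we get
$YY^*=\pi_\theta(q)$. Also $Y\pi_\theta(p_n)=\pi_\theta(p_{n+1})Y$, so by
induction
$$Y^kY^{*k}=\pi_\theta(q_k),\qquad q_k=\sum_{n>k}p_n .$$

By (\ref{bend}), $c(\xi\ot e_i)=s_i^*R(\xi)Y\Lambda(c)$ for bendable $c$ with
$\theta(c^*c)<\infty$. By (\ref{appr}) this holds for all $c$ with
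$\theta(c^*c)<\infty$. Thus $\xi\ot e_i$ is $\theta$-bounded and
$R(\xi\ot e_i)=s_i^*R(\xi)Y$. Iterating,
$$R(\xi\ot j\zeta)=s_\zeta^*R(\xi)Y^k$$
for basis vectors $\zeta$ of $\clh_k$, and hence for all $\zeta$ by antilinearity
and continuity. The lemma follows, since $R(\xi)\pi_\theta(q_k)=q_kR(\xi)$ and
$q_ks_\zeta=s_\zeta$. \qed

\begin{ppsn}\label{haar}
$(\clm,\hat\Delta)$ is a locally compact quantum group.
\end{ppsn}
\pf
Let $\psi$ be the n.s.f. weight on $\clm$ given by (F3) and Lemma \ref{mod}. Let
$\zeta\in\clh_k$ be a unit vector. Then
$(\id\ot\omega_{\zeta,\zeta})\hat\Delta(x)=s_\zeta^*xs_\zeta$. As $A$ acts only
on the first leg, Lemma \ref{frob} gives
$$\psi(s_\zeta^*\Theta(\xi)s_\zeta)=\|A^{1/2}(\xi\ot j\zeta)\|^2
=\|A^{1/2}\xi\|^2=\psi(\Theta(\xi))$$
for every $\theta$-bounded $\xi$. Every $x\in\clm_+$ equals
$\sum_i\Theta(x^{1/2}\xi_i)$, with $\xi_i$ as in (F3). Since $\clm$ is block
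diagonal, every normal state on it is a countable convex combination of states
$\omega_{\zeta,\zeta}$ of the above kind. By normality, $\psi$ is right
invariant.

By (T2), $x\mapsto jx^*j$ is an anti-automorphism of $\clm$. It reverses
$\hat\Delta$, so it transforms $\psi$ into a left invariant n.s.f. weight. \qed

\begin{thm}\label{TK}
Suppose that $\clt\subseteq\clb(\clf)$ generates a proper tensor system $\clc$.
Then there is a second countable locally compact quantum group $G$ with trivial
scaling group, and an orthogonal representation $U\in M(\clk(\clh)\ot\clq)$,
where $\clq=C_0^u(G)$, with the following properties.
\begin{enumerate}
\item[(i)] The entries $U_{kl}$ generate the $C^*$-algebra $\clq$, and
$\Mor(U)=\clc$.
\item[(ii)] The map $\pi\mapsto(\id\ot\pi)(U)$ is a bijection from the
nondegenerate representations of $\clq$ onto the orthogonal unitaries $u$ with
$\clt\subseteq\Mor(u)$.
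\item[(iii)] If $V$ is an orthogonal representation on $\clh$ of a locally
compact quantum group $H$, and $\clt\subseteq\Mor(V)$, then exactly one
homomorphism $H\to G$ carries $U$ to $V$.
\end{enumerate}
\end{thm}
\pf
Let $G$ be the dual of $(\clm,\hat\Delta)$. It is second countable because $\clf$
is separable. By the definition of $\hat\Delta$, a unitary
$V\in\clm\ot\clb(\cle)$ satisfies $(\hat\Delta\ot\id)(V)=V_{13}V_{23}$ exactly
when $V=\bu$, where $u$ is its first block. So such unitaries correspond to the
unitaries $u$ with $\clc\subseteq\Mor(u)$. By Lemma \ref{mor}, these are
precisely the orthogonal $u$ with $\clt\subseteq\Mor(u)$. Taking for $U$ the
first block of $\IU$, we obtain (i) and (ii) from (F1).

In (iii), statement (ii) gives a unique representation $\pi$ of $\clq$ on
$L^2(H)$ with $(\id\ot\pi)(U)=V$. Since $V$ is a unitary in
$M(\clk(\clh)\ot C_0(H))$, $\pi$ is a nondegenerate map into $M(C_0(H))$. It
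intertwines the coproducts on the generators, hence everywhere.

Finally, the antipode sends $U_{kl}$ to $U_{lk}^*=U_{lk}$, so its square fixes
the generators. This square is the analytic generator of the scaling group, which
is therefore trivial. \qed

The theorem has a converse, which will not be needed later.

\begin{ppsn}
Every second countable locally compact quantum group $G$ with trivial scaling
group arises from a proper tensor system.
\end{ppsn}
\pf
Let $\clh=L^2(G)$, let $j$ be the modular conjugation, $\varphi$ the left Haar
weight and $V$ the right regular representation. The unitary antipode sends
$V_{\eta,\xi}$ to $V_{j\xi,j\eta}$, and the antipode sends it to $V_{\xi,\eta}^*$
\cite{KV}. These maps agree, so $V$ is orthogonal and $\clc=\Mor(V)$ is a tensor
system.

Choose a positive injective $x\in L^\infty(G)$ with $\varphi(x)=1$, and a
positive injective $\rho$ of trace one. Put
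$$y=(\id\ot\id\ot\varphi)\big(V^{(2)}(x\ot\rho\ot1)V^{(2)*}\big).$$
Since $V(x\ot1)V^*=\Delta(x)$, we have $y\leq1$. Invariance of $\varphi$ gives
$y\in\clc$, and faithfulness shows that $y$ is injective. Orthogonality gives
$(\Tr\ot\id)(V(\rho\ot1)V^*)=1$, so $T_r(y)=(\id\ot\varphi)\Delta(x)=1_\clh$.
Thus $y^{1/2}$ is bendable, and $\clc$ is proper.

By the pentagon equation each $V^{(n)}$ is a multiple of $V$. So restriction to
$\clh_1$ identifies $\clc'$ with the von Neumann algebra generated by the first
leg of $V$, with $(\hat\Delta\ot\id)(V)=V_{13}V_{23}$. Its dual is $G$. \qed

\section{Quantum isometry group of a noncompact noncommutative manifold}

The definition in \cite{gos} uses a spectral triple only through its algebra,
its volume trace and its Laplacian. We take these as the given data. Let $\cln$
be a von Neumann algebra with separable predual and $\tau$ an n.s.f. trace on it.
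Put $\clh=L^2(\cln,\tau)$, $\cln_2=\cln\cap\clh$ and $j\xi=\xi^*$. The algebra
$\cln$ acts by left multiplication, and $x^\circ$ denotes right multiplication by
$x$.

Let $\cls$ be a set of bounded self-adjoint operators on $\clh$ which commute
with $j$. We assume that it contains an injective operator $K$, and that:
\begin{enumerate}
\item[(A1)] (regularity) $\{\xi\in\clh:K\xi\in\cln_2\}$ is dense in $\clh$;
\item[(A2)] (local summability) $\{x\in\cln_2:xK\mbox{ is Hilbert--Schmidt}\}$ is
dense in $\clh$;
\item[(A3)] (connectedness) the only elements of $\cln$ commuting with $\cls$ are
the scalars.
\end{enumerate}
For a manifold with Laplacian $\cll\leq0$ we take $\cls=\{K\}$ with $K=f(\cll)$.
Here $f$ is any bounded, strictly positive, injective Borel function; typical
choices are $K=e^{\cll}$ and $K=(1-\cll)^{-s}$. Commuting with $K$ is then the
same as commuting with $\cll$. Larger sets $\cls$ are needed in Section 4.

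For $\omega\in\clb(\cle)_*$ we abbreviate $(\id\ot\omega)\circ\alpha$ and
$(\id\ot\omega)(u)$ to $\alpha_\omega$ and $u_\omega$.

\begin{dfn}\label{fam}\rm
An \emph{isometric family} is a normal unital $*$-homomorphism
$\alpha:\cln\to\cln\ot\clb(\cle)$ for which there is a unitary $u$ on
$\clh\ot\cle$, commuting with $\cls\ot1$, such that
\begin{equation}\label{impl}
\alpha_\omega(x)=u_\omega x\qquad(x\in\cln_2,\ \omega\in\clb(\cle)_*).
\end{equation}
An action $\cln\to\cln\ot L^\infty(H)$ of a locally compact quantum group is
\emph{isometric} if it is an isometric family.
\end{dfn}

In words, $\alpha$ preserves the volume, and its extension to $L^2$ is a unitary
commuting with the Laplacian. Clearly $\alpha$ determines $u$.

\begin{lmma}\label{ad}
(i) For an isometric family, $u$ is orthogonal and $\alpha(x)=u(x\ot1)u^*$.\\
(ii) Let $u$ be a unitary such that $\alpha(x):=u(x\ot1)u^*$ lies in
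$\cln\ot\clb(\cle)$ for all $x\in\cln$. If (\ref{impl}) holds on a subset of
$\cln_2$ which is total in $\clh$, then it holds on $\cln_2$.
\end{lmma}
\pf
(i) If $\omega$ is self-adjoint, $u_\omega$ commutes with $j$, so
$\omega(u_{kl})$ is real. Thus $u$ is orthogonal. Let $(f_k)$ be an orthonormal
basis of $\cle$, and let $x\in\cln$, $y\in\cln_2$. Then
$$\alpha_{\omega_{f,e}}(xy)=
\sum_k\alpha_{\omega_{f,f_k}}(x)\,\alpha_{\omega_{f_k,e}}(y)$$
$\sigma$-weakly. By (\ref{impl}) the sum also converges in $\clh$, to
$(1\ot\lgl f|)\alpha(x)u(y\ot e)$. Hence $u(xy\ot e)=\alpha(x)u(y\ot e)$.

(ii) For a given $x\in\cln_2$, (\ref{impl}) is equivalent to
\begin{equation}\label{impl2}
\alpha(x)(z\ot e)=(z^\circ\ot1)u(x\ot e)\qquad(z\in\cln_2,\ e\in\cle).
\end{equation}
Since $\alpha(\cln)$ commutes with $z^\circ\ot1$, the elements $x$ satisfying
(\ref{impl2}) form a left ideal. It is dense in $\clh$, hence weakly dense in
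$\cln$, so it contains a net $0\leq y_\lambda\uparrow1$. For $x\in\cln_2$ we have
$xy_\lambda\to x$ both strongly and in $\clh$, and (\ref{impl2}) passes to the
limit. \qed

To apply Theorem \ref{TK} we must encode the multiplication by a bounded
operator. By (A1) we can choose the basis $(e_i)$ so that the self-adjoint
vectors $a_i=Ke_i$ lie in $\cln_2$. Put $\Gamma=\sum_ia_i^2$. For a classical
manifold and $K=e^\cll$, this is the heat kernel at time $2$ on the diagonal. For
$x\in\cln_2$, the sum $\sum_i\|a_ix^*\|_2^2$ is the square of the
Hilbert--Schmidt norm of $xK$. So, by (A2), $\Gamma$ is a densely defined
operator affiliated with $\cln$. Define
$$\gamma=(1+\Gamma)^{-1/2}\in\cln,\qquad K'=\gamma\gamma^\circ K,\qquad
b_i=K'e_i=\gamma a_i\gamma .$$
Then $K'$ is injective with dense range, and $\sum_ib_i^2\leq1$. Hence
$K'\clh\subseteq\cln_2$, and
$$m:\clh_2\to\clh,\qquad m(\xi\ot\eta)=(K'\xi)\eta$$
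is a contraction. The $b_i$ generate $\cln$. Indeed, they are total in $\clh$, so
$\tau$ is semifinite on the von Neumann algebra they generate, and the trace
preserving conditional expectation onto it is the identity on $\clh$. We put
$$\clt=\cls\cup\{\gamma,m\}.$$

\begin{lmma}\label{gam}
Every isometric family satisfies $\alpha(\gamma)=\gamma\ot1$.
\end{lmma}
\pf
For $\zeta\in\clh\ot\cle$ put $z_l=(a_l\ot1)\zeta$ and $z_k'=\alpha(a_k)\zeta$.
Let $\chi\in\cln_2$. Then
$\sum_le_l\ot z_l^\chi=(K(\chi^*)^\circ\ot1)\zeta$, so $(z_l^\chi)_l$ is square
summable and depends continuously on $\zeta$. In $\clh$ we have
$$\alpha_\omega(a_k)=u_\omega Ke_k=Ku_\omega e_k=\sum_l\omega(u_{lk})a_l .$$
This gives $z_k'^{\chi}=\sum_lu_{lk}z_l^\chi$ for elementary tensors $\zeta$, and
hence for all $\zeta$. Since $\cln_2$ contains an orthonormal basis of $\clh$,
(\ref{sq}) shows that $\sum_k\alpha(a_k)^2=\Gamma\ot1$ in the extended positive
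cone. The claim follows by normality of $\alpha$. \qed

\begin{lmma}\label{same}
The unitaries of isometric families are exactly the orthogonal unitaries $u$ with
$\clt\subseteq\Mor(u)$.
\end{lmma}
\pf
By Lemmas \ref{ad} and \ref{gam}, a unitary of either kind is orthogonal and
commutes with $\cls$ and $\gamma$. By (T2) it commutes with
$\gamma^\circ=j\gamma j$, and so with $K'$. The condition $m\in\Mor(u)$ reads
\begin{equation}\label{mult}
u(b_k\ot1)u^*=\sum_lb_l\ot u_{lk}\quad\mbox{for all }k.
\end{equation}
The right hand side belongs to $\cln\ot\clb(\cle)$, and its slice by $\omega$ is
$K'u_\omega e_k=u_\omega b_k$. For an isometric family it is therefore
$\alpha(b_k)$, and (\ref{mult}) holds.

Conversely, assume (\ref{mult}). Then $u(\cln\ot1)u^*\subseteq\cln\ot\clb(\cle)$,
and (\ref{impl}) holds for every $b_k$. Now apply Lemma \ref{ad}(ii). \qed

\begin{lmma}\label{prop}
The tensor system $\clc$ generated by $\clt$ is proper.
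\end{lmma}
\pf
Let $\mathcal Y\subseteq\clb(\clh)$ be the span of the operators
$(\lgl\chi|\ot1)b$, where $n\geq0$, $b\in p_{n+1}\clc p_1$ and
$\chi\in\clh^{\ot n}$. It is an algebra, because
$$(\lgl\chi'|\ot1)b'\,(\lgl\chi|\ot1)b=(\lgl\chi\ot\chi'|\ot1)(1\ot b')b .$$
It contains $1$, the set $\cls$, and all $b_i=(\lgl e_i|\ot1)m^*$. By (A3),
$\cln'\cap\cls'=j(\cln\cap\cls')j=\IC$. So $\mathcal Y$ is weakly dense in
$\clb(\clh)$.

The operator $m'=jmj\in\clc$ is given by $m'(\xi\ot\eta)=\xi(K'\eta)$. It is
bendable, since $T_r(m'^*m')=\sum_i(b_i^\circ)^2\leq1$. Therefore
$(1\ot m')(b\ot1)\in\clc p_2$ is bendable for every $b$ as above. Suppose that
all these operators annihilate $\zeta\in\clh_2$. Then $m'(y\ot1)\zeta=0$ for
$y\in\mathcal Y$, and hence for all $y\in\clb(\clh)$. Taking $y$ of rank one, we
get $\xi(K'\eta)=0$ for every $\xi\in\clh$ and every slice
$\eta=(\lgl\xi'|\ot1)\zeta$. As $K'$ is injective, $\zeta=0$. \qed

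We can now prove the main result of this section.

\begin{thm}\label{manifold}
Assume (A1)--(A3). There is a second countable locally compact quantum group
$G=QISO(\cln,\tau,\cls)$, with trivial scaling group, which acts faithfully and
isometrically on $\cln$. Every isometric action of a locally compact quantum
group $H$ is induced by a unique homomorphism $H\to G$. More generally, the
isometric families correspond bijectively to the nondegenerate representations of
$C_0^u(G)$.
\end{thm}
\pf
By Lemma \ref{prop}, Theorem \ref{TK} applies to $\clt$. Part (ii) of that
theorem and Lemma \ref{same} give the last assertion.

Let $U^r\in\clb(\clh)\ot L^\infty(G)$ be the reduced form of $U$. Then
$\alpha(x)=U^r(x\ot1)U^{r*}$ is an isometric family with values in
$\cln\ot L^\infty(G)$. It is an action because $U^r$ is a representation. By
(\ref{impl}), the slices of $\alpha(\cln)$ generate the same von Neumann algebra
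as the entries of $U^r$, namely $L^\infty(G)$. So the action is faithful.

For an isometric action of $H$, (\ref{impl}) and the action identity show that
its unitary is a representation of $H$. Now use Lemma \ref{same} and Theorem
\ref{TK}(iii). \qed

\begin{rmrk}\rm
In the compact setting of \cite{gos}, \cite{BG}, the eigenvectors of $\cll$ lie
in the algebra and $\ker\cll=\IC1$. So (A1)--(A3) hold if $f$ decays fast enough.
The representation $U$ preserves the finite dimensional eigenspaces. Hence $G$ is
compact, and its action is smooth and isometric in the sense of those papers.
Conversely, such actions give isometric families, by \cite[Lemma 2.12]{gos}. The
two quantum isometry groups therefore agree.
\end{rmrk}

\begin{xmpl}\rm
Every connected Riemannian manifold satisfies (A1)--(A3), with $K=e^\cll$ for the
Friedrichs Laplacian. Indeed, the heat kernel is sub-Markovian, continuous and
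strictly positive.
\end{xmpl}

\begin{xmpl}\rm
Let $\vartheta$ be a real skew form on $\IR^n$. The Moyal space is the twisted
group von Neumann algebra generated by unitaries with
$\lambda(p)\lambda(p')=e^{i\vartheta(p,p')}\lambda(p+p')$. Here
$\clh=L^2(\IR^n)$, and $\cll$ is multiplication by $-|p|^2$. Take $K=e^\cll$.
Then $K\clh\subseteq L^1(\IR^n)$, which gives (A1). The integral kernel of $xK$
has modulus $|x(p-p')|e^{-|p'|^2}$, which gives (A2). If $x\in\cln$ commutes with
$\cll$, it commutes with the group commutators of $e^{it\cll}$ and
$\lambda(p)^\circ$. Up to phases, these are the multiplications by the characters
of $\IR^n$. So $x$ is a translation invariant multiplication operator, which
gives (A3).

Thus the Moyal space has a locally compact quantum isometry group. It is not
compact, since the translations give characters of $\clq$ which tend pointwise to
zero. It is not classical if $\vartheta\neq0$. To see this, take $O\in O(n)$
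which does not preserve $\vartheta$, and a continuous projective representation
with
$$w(p)w(p')=e^{i\vartheta(p,p')-i\vartheta(Op,Op')}w(p+p').$$
Then $\lambda(p)\mapsto\lambda(Op)\ot w(p)$ is an isometric family, with unitary
$u(\xi\ot e)(Op)=\xi(p)w(p)e$, and the $w(p)$ do not commute. For $n=2$ this is
the mechanism which produces the noncommutative summands found in \cite{BG} for
the two-torus.
\end{xmpl}

\section{Quantum isometry group of a proper metric space}

Let $(X,d)$ be a nonempty metric space whose closed balls are compact. For real
$g\in C_c([0,\infty))$ and $y\in X$ put $k_{g,y}=g(d(\cdot,y))$. By the
Stone--Weierstrass theorem these functions generate $C_0(X)$. We write
$g_r(t)=\max(1-t/r,0)$ for $r>0$.

\begin{dfn}\label{qiso}\rm
A \emph{quantum isometry} of $X$ is a family $(\alpha_x)_{x\in X}$ of
nondegenerate representations of $C_0(X)$ on a Hilbert space $\cle$, for which
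there is a second such family $(\alpha'_y)$ with
\begin{equation}\label{iso}
\alpha_x(k_{g,y})=\alpha_y'(k_{g,x})\quad\mbox{for all }g,x,y .
\end{equation}
An action $C_0(X)\to M(C_0(X)\ot C_0(H))$ is \emph{isometric} if its evaluations
at the points of $X$ form a quantum isometry on $L^2(H)$.
\end{dfn}

The family $\alpha'$ is unique and plays the role of the inverse. For $\cle=\IC$,
(\ref{iso}) is the identity $d(\phi x,y)=d(x,\phi^{-1}y)$ characterizing a
surjective isometry $\phi$. For finite $X$ it is Banica's condition \cite{ban}.
For a compact quantum group with bounded antipode $S$, the condition of
\cite{gos2} is (\ref{iso}) with $\alpha_y'=S\circ\alpha_y$.

For each $f\in C_0(X)$, the map $x\mapsto\alpha_x(f)$ is norm continuous and
tends strongly to zero at infinity. Indeed, the functions with this property form
a closed subalgebra, which contains every $k_{g,y}$ by (\ref{iso}).

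\begin{lmma}\label{meas}
There is a Radon measure $\mu$ on $X$, with full support and with
$\sup_x\mu(B(x,r))<\infty$ for all $r$, such that every quantum isometry
satisfies
\begin{equation}\label{dual}
\int h(x)\alpha_x(f)\,d\mu(x)=\int f(y)\alpha'_y(h)\,d\mu(y)
\qquad(f,h\in C_c(X)).
\end{equation}
Moreover, if $g\geq0$ and $v_g(x)=\mu(k_{g,x})$, then $\alpha_x$ is supported on
the set $\{v_g=v_g(x)\}$.
\end{lmma}
\pf
\emph{Orbits.} A quantum isometry and a unit vector $e$ give an operator
$Pf(x)=\lgl e,\alpha_x(f)e\rgl$ on $C_0(X)$. Let $\clp$ be the set of convex
combinations of finite products of all these operators. It contains the identity,
and each $\delta_xP$ is a probability measure. For a finite positive measure
$\nu$, write $k_g\nu=\int k_{g,y}\,d\nu(y)$. Every $P\in\clp$ has a partner
$P'\in\clp$ such that
\begin{equation}\label{part}
(Pk_{g,y})(x)=(P'k_{g,x})(y),\quad\mbox{equivalently}\quad
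P(k_g\nu)=k_g(\nu P').
\end{equation}
For the generators this is (\ref{iso}), and $P_2'P_1'$ is a partner of $P_1P_2$.

Let $O(x)$ be the smallest closed set carrying all $\delta_xP$, $P\in\clp$. If
$f\geq0$ vanishes on $O(x)$, so does $Pf$, because $\clp$ is a semigroup. Hence
$z\in O(x)$ implies $O(z)\subseteq O(x)$. Also, $z\in O(x)$ if and only if for
each $r>0$ there is $P$ with $(Pk_{g_r,z})(x)>0$. By (\ref{part}), this condition
is symmetric in $x$ and $z$. So the sets $O(x)$ partition $X$. Fix one of them,
$O$. Then $\clp$ acts on $C_0(O)$, and (\ref{part}) remains true there.

\emph{A measure on $O$.} For $f\in C_c(O)_+$ put
$$N_r(f)=\inf\{\nu(O):\nu\mbox{ a finite positive measure on }O,\
k_{g_r}\nu\geq f\mbox{ on }O\}.$$
This is monotone, subadditive and positively homogeneous, and
$\|f\|_\infty\leq N_r(f)<\infty$. By (\ref{part}), $f\leq Pf_1$ implies
$N_r(f)\leq N_r(f_1)$. If $f_1\neq0$, then at each point of $O$ some $Pf_1$ is
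positive. By compactness and convexity, $f\leq CPf_1$ for some $C>0$ and
$P\in\clp$. So we may fix a nonzero $f_0\in C_c(O)_+$ and define
$$I(f)=\lim N_r(f)/N_r(f_0),$$
where $r\to0$ along a fixed ultrafilter. We have $0<I(f)<\infty$ for $f\neq0$.

Let $\phi:O\to[0,1]$ be uniformly continuous, with modulus of continuity
$\varepsilon(r)$. Then
\begin{equation}\label{loc}
\phi\cdot k_{g_r}\nu\leq k_{g_r}\big((\phi+\varepsilon(r))\nu\big).
\end{equation}
Given $f$, choose $\nu_r$ with $k_{g_r}\nu_r\geq f$ and
$\nu_r(O)\leq(1+r)N_r(f)$, and put $\ell_f(\phi)=\lim\nu_r(\phi)/N_r(f_0)$. By
(\ref{loc}), $I(\phi f)\leq\ell_f(\phi)$ and $I((1-\phi)f)\leq\ell_f(1-\phi)$.
The right hand sides add up to $I(f)$, and the left hand sides to at least
$I(f)$. Therefore
$$I(\phi f)=\ell_f(\phi).$$
Taking $f=1$ on a given compact set, we see that $I$ is additive. So $I$ is
integration against a Radon measure $\mu_O$ with support $O$.

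For $h\in C_c(O)$ with $0\leq h\leq1$ we have
$h\,Pf\leq h\,k_{g_r}(\nu_rP')$. Since $P'h\in C_0(O)$ is uniformly continuous,
(\ref{loc}) gives
$$\mu_O(h\,Pf)\leq\ell_f(P'h)=\mu_O(f\,P'h).$$
By symmetry this is an equality. Thus $\mu_O$, viewed as a measure on $X$,
satisfies (\ref{dual}).

\emph{Volumes of balls.} Let $\mu$ be any Radon measure satisfying (\ref{dual}).
Letting $h$ or $f$ increase to $1$ gives
\begin{equation}\label{inv}
\int\alpha_x(f)\,d\mu(x)=\int\alpha'_x(f)\,d\mu(x)=\mu(f)1
\qquad(f\in C_c(X))
\end{equation}
in the weak sense. If $P$ comes from a unit vector $e$, then by Tonelli's theorem
$$Pv_g(x)=\int(Pk_{g,y})(x)\,d\mu(y)=\mu(P'k_{g,x})=v_g(x).$$
As $e$ is arbitrary, the positive operator obtained by integrating $v_g$ against
the spectral measure of $\alpha_x$ is the scalar $v_g(x)$. So $\alpha_x$ is
supported on the closed set $\{v_g=v_g(x)\}$. It follows that $v_g$ is constant
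on orbits.

Apply this to $\mu_O$. It shows that $\mu_O(B(z,2r))$ is bounded for $z\in O$,
and hence that $\mu_O(B(x,r))$ is bounded for $x\in X$. Finally, take a dense
sequence $(x_n)$ and put $\mu=\sum_nc_n\mu_{O(x_n)}$, where $c_n>0$ and
$c_n\sup_x\mu_{O(x_n)}(B(x,n))\leq2^{-n}$. \qed

Fix this measure and let $\cln=L^\infty(X,\mu)$, $\clh=L^2(X,\mu)$. By the Schur
test, $K_g\xi(x)=\lgl k_{g,x},\xi\rgl$ defines a bounded self-adjoint operator on
$\clh$. It is also bounded from $\clh$ to $C_0(X)$. For rational $r>0$ and
$n\geq1$ put $\phi_{r,n}=\min(n,1/v_{g_r})$, and enumerate the operators
$\phi_{r,n}K_{g_r}$ as $L_1,L_2,\ldots$.

For $h\in C_c(X)$, the averages $(K_{g_r}h)/v_{g_r}$ tend uniformly to $h$ as
$r\to0$, with supports in a fixed compact set. For rational $r$ each of them is
of the form $L_ih$. So the ranges of the $L_i$ span a dense subspace both of
$C_0(X)$ and of $\clh$. Put $K=\sum_i\varepsilon_iL_iL_i^*$, with
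$\varepsilon_i>0$ so small that the series converges in $\clb(\clh)$ and in
$\clb(\clh,C_0(X))$. Let $\cls$ consist of $K$, all $K_g$ and all $\phi_{r,n}$.

The operator $K$ is injective. Since it is bounded from $\clh$ to $C_0(X)$, (A1)
and (A2) hold. If $f\in\cln$ commutes with every $K_g$, then
$(f(x)-f(y))g(d(x,y))=0$ almost everywhere for every $g$. This proves (A3).

\begin{lmma}\label{corr}
The formula $\alpha(f)(x)=\alpha_x(f)$, $f\in C_0(X)$, gives a bijection between
the quantum isometries of $X$ and the isometric families of $(\cln,\mu,\cls)$.
\end{lmma}
\pf
Given a quantum isometry, put $u(f\ot e)(x)=\alpha_x(f)e$ for $f\in C_c(X)$, and
define $u'$ in the same way from $\alpha'$. Both are isometries by (\ref{inv}),
and $u'=u^*$ by (\ref{dual}). So $u$ is unitary. For $f\in C_0(X)$,
$u(f\ot1)u^*$ is multiplication by $x\mapsto\alpha_x(f)$, so Lemma \ref{ad}(ii)
applies. The last part of Lemma \ref{meas} shows that $u$ commutes with
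$\phi_{r,n}$. For $h\in C_c(X)$, using (\ref{dual}) in the second line,
\begin{equation}\label{ker}
\begin{aligned}
(u(K_gh\ot e))(x)&=\int h(y)\,\alpha_x(k_{g,y})e\,d\mu(y),\\
((K_g\ot1)u(h\ot e))(x)&=\int h(y)\,\alpha'_y(k_{g,x})e\,d\mu(y).
\end{aligned}
\end{equation}
So $u$ commutes with every $K_g$, and therefore with $\cls$.

Conversely, let $(\alpha,u)$ be an isometric family. If $L_i=\phi K_g$, then
$\alpha_\omega(L_ih)=L_iu_\omega h$. Hence $\alpha(L_ih)$ is the bounded norm
continuous function
\begin{equation}\label{entry}
x\mapsto\phi(x)\,u_{k_{g,x},h}.
\end{equation}
By density, $\alpha(f)$ is a norm continuous function for every $f\in C_0(X)$.
Since $\mu$ has full support, evaluation gives representations $\alpha_x$.

Put $\alpha'(f)=u^*(f\ot1)u$. This commutes with $\cln\ot1$, so it lies in
$\cln\ot\clb(\cle)$. For $f,y,z\in\cln_2$, (\ref{impl2}) gives
$$\lgl y\ot e,\alpha'(f)(z\ot e')\rgl
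=\lgl u(y\ot e),\alpha(z)(f\ot e')\rgl
=\lgl\bar zy\ot e,u^*(f\ot e')\rgl .$$
Thus $(\alpha',u^*)$ is also an isometric family. We obtain representations
$\alpha_y'$, and (\ref{dual}) holds because $u^*$ is the adjoint of $u$. Now
(\ref{ker}) and continuity give (\ref{iso}). Taking $g=g_r$ in (\ref{iso}) and
letting $r\to\infty$, we see that all $\alpha_x$ and $\alpha_y'$ have the same
support projection. It is $1$, because $\alpha$ is normal and unital. \qed

\begin{thm}\label{metric}
Let $X$ be any proper metric space. There is a second countable locally compact
quantum group $G=QISO(X,d)$ with trivial scaling group, and an action
$\alpha:C_0(X)\to M(C_0(X)\ot\clq)$, where $\clq=C_0^u(G)$, such that:
\begin{enumerate}
\item[(i)] the elements $\alpha_x(f)$ belong to $\clq$ and generate it, and
$\pi\mapsto(\pi\circ\alpha_x)_x$ is a bijection from the nondegenerate
representations of $\clq$ onto the quantum isometries of $X$;
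\item[(ii)] the action is continuous and proper, that is,
$\alpha(C_0(X))(1\ot\clq)$ spans a dense subspace of $C_0(X)\ot\clq$, and
$\alpha(C_0(X))(C_0(X)\ot1)\subseteq C_0(X)\ot\clq$;
\item[(iii)] every isometric action of a locally compact quantum group $H$ on $X$
is induced by a unique homomorphism $H\to G$.
\end{enumerate}
\end{thm}
\pf
Take $G=QISO(\cln,\mu,\cls)$ and $\alpha(f)=U(f\ot1)U^*$, with $\clq$ faithfully
represented. By (\ref{entry}) and density, $x\mapsto\alpha_x(f)$ is a bounded
norm continuous function with values in $\clq$. This gives properness. For real
$f,h\in C_c(X)$ we have $U_{h,f}=\int h(x)\alpha_x(f)\,d\mu(x)$, so the
$\alpha_x(f)$ generate $\clq$. The rest of (i), and (iii), follow from Theorem
\ref{manifold} and Lemma \ref{corr}.

It remains to prove continuity. The map $L_i\ot1$ is bounded from the Hilbert
$\clq$-module $\clh\ot\clq$ to $C_0(X)\ot\clq$, and
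$$(L_i\ot1)U(h\ot a)=\alpha(L_ih)(1\ot a).$$
Since $U$ is a unitary of this module, these elements have the same closed span
as the elements $L_ih\ot a$. That span is $C_0(X)\ot\clq$. \qed

By (i), the quantum group does not depend on the choice of $\mu$.

\begin{xmpl}\rm
If $X$ is the vertex set of a connected locally finite graph, the quantum
isometries are the magic unitaries $(\alpha_x(\delta_y))_{x,y}$ which preserve
the path distance. We recover the quantum automorphism group of \cite{RV}.
\end{xmpl}

\begin{xmpl}\rm
Let $X$ be the Euclidean product of $\IR$ and the four-regular metric tree. The
branches at a vertex exhibit $X$ as four copies of a space $Z$ glued along a
line. For a $4\times4$ magic unitary $(w_{kl})$, put
$\alpha_{(k,z)}(f)=\sum_lf(l,z)w_{kl}$, as in Huang's construction \cite{huang}.
The distance from $(k,z)$ to $(l,z')$ depends on $k,l$ only through whether
$k=l$. So (\ref{iso}) holds, with $\alpha'$ defined by the transposed matrix.
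Hence $\clq$ is noncommutative. It is not unital, because the translations give
characters which tend pointwise to zero. Thus this connected geodesic space has a
quantum isometry group which is neither classical nor compact.
\end{xmpl}

\begin{rmrk}\rm
Our volumes are traces, and accordingly our quantum groups have trivial scaling
group. In the compact case, twisted volumes are treated in \cite{BG2}. We leave
open whether Theorem \ref{TK} has a version with twisted partial traces which
yields all second countable locally compact quantum groups.
\end{rmrk}

\begin{thebibliography}{99}
\bibitem{ban} T. Banica, Quantum automorphism groups of small metric spaces,
Pacific J. Math. 219 (2005).
\bibitem{barg} V. Bargmann, On unitary ray representations of continuous groups,
Ann. of Math. 59 (1954).
\bibitem{BG} J. Bhowmick and D. Goswami, Quantum isometry groups: examples and
computations, Comm. Math. Phys. 285 (2009).
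\bibitem{BG2} J. Bhowmick and D. Goswami, Quantum group of orientation preserving
Riemannian isometries, J. Funct. Anal. 257 (2009).
\bibitem{CG} A. Chirvasitu and D. Goswami, Existence and rigidity of quantum
isometry groups for compact metric spaces, Comm. Math. Phys. 380 (2020).
\bibitem{con} A. Connes, On the spatial theory of von Neumann algebras,
J. Funct. Anal. 35 (1980).
\bibitem{DW} D. van Dantzig and B. L. van der Waerden, \"Uber metrisch homogene
R\"aume, Abh. Math. Sem. Univ. Hamburg 6 (1928).
\bibitem{gos} D. Goswami, Quantum group of isometries in classical and
noncommutative geometry, Comm. Math. Phys. 285 (2009).
\bibitem{gos2} D. Goswami, Existence and examples of quantum isometry groups for
a class of compact metric spaces, Adv. Math. 280 (2015).
\bibitem{GJ} D. Goswami and S. Joardar, Non-existence of faithful isometric
action of compact quantum groups on compact, connected Riemannian manifolds,
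Geom. Funct. Anal. 28 (2018).
\bibitem{haa} U. Haagerup, Operator valued weights in von Neumann algebras I,
J. Funct. Anal. 32 (1979).
\bibitem{huang} H. Huang, Faithful compact quantum group actions on connected
compact metrizable spaces, J. Geom. Phys. 70 (2013).
\bibitem{kus} J. Kustermans, Locally compact quantum groups in the universal
setting, Internat. J. Math. 12 (2001).
\bibitem{KV} J. Kustermans and S. Vaes, Locally compact quantum groups in the von
Neumann algebraic setting, Math. Scand. 92 (2003).
\bibitem{loomis} L. H. Loomis, Haar measure in uniform structures, Duke Math. J.
16 (1949).
\bibitem{MRW} R. Meyer, S. Roy and S. L. Woronowicz, Homomorphisms of quantum
groups, M\"unster J. Math. 5 (2012).
\bibitem{rol} L. Rollier, Equivariant Tannaka--Krein reconstruction and quantum
automorphism groups of discrete structures, preprint (2024).
\bibitem{RV} L. Rollier and S. Vaes, Quantum automorphism groups of connected
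locally finite graphs and quantizations of discrete groups, Int. Math. Res. Not.
(2024).
\bibitem{woro} S. L. Woronowicz, Tannaka--Krein duality for compact matrix
pseudogroups. Twisted $SU(N)$ groups, Invent. Math. 93 (1988).
\end{thebibliography}

\end{document}
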